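# Second adjointness for categorical representations of loop groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U,\bar U$ be the unipotent radicals of opposite parabolic subgroups of a reductive group $G$ in characteristic zero. As a categorical form of Bernstein's second adjointness, Raskin proposed that the natural functor $\mathcal C^{LU}\to\mathcal C_{L\bar U}$ should be an equivalence for every category $\mathcal C$ acted on by the loop group. This is known at Iwahori level and fails in general. We prove it for all *restricted* categories, for all parabolic subgroups and at every depth. For arbitrary $\mathcal C$ we show that the functor is conservative, that its image generates, and that it is an equivalence on restricted parts. The method is a categorical version of Dat's comparison of parahoric and parabolic functors.

**Contents.** 1. Introduction. 2. Heisenberg groups and wall crossing. 3. Types and commutation with the Jacquet functors. 4. Second adjointness. 5. Existence of types. 6. Restricted categories. A. An example.

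## 1 Introduction

**1.1 The problem.** Let $k$ be an algebraically closed field of characteristic $0$ and $G$ a connected reductive $k$-group. Let $P=MU$ and $\bar P=M\bar U$ be opposite parabolic subgroups. In the local geometric Langlands program, smooth representations are replaced by DG categories $\mathcal C$ with a strong action of the loop group $LG$. Such a category has two kinds of Jacquet module, invariants and coinvariants. They are related by the $LM$-equivariant functor
$$\Phi:\ \mathcal C^{LU}\hookrightarrow \mathcal C\xrightarrow{\ \mathrm{pr}\ }\mathcal C_{L\bar U}.$$

Raskin conjectured that $\Phi$ is an equivalence when $P$ is a Borel subgroup, as a categorification of Bernstein's second adjointness (see [Ch, §1.1]). He proved this after taking invariants under the arc group of the torus [Ra]. Chen [Ch] proved it for every $P$ when $\mathcal C$ is the category of D-modules on the affine Grassmannian or on the affine flag variety. These results are all at Iwahori level.

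Chen also reports that D. Yang found a counterexample to the general conjecture. A similar obstruction occurs for finite-dimensional groups. There, Gaitsgory, Rozenblyum and Varshavsky [GRV, §5] show that the intertwining functor becomes invertible on "spectrally finite" representations, whose parameters do not vary continuously. The question left open is whether second adjointness survives for loop groups beyond Iwahori level. We answer it here.

**1.2 Main theorems.** In 3.4 we define *types* $\mathfrak t$. These are analogues of Yu's generic characters [Yu], completed by a tame character. A type cuts out a full subcategory $\mathcal X^{\mathfrak t}$ of any category $\mathcal X$ acted on by the loop group. The *restricted part* $\mathcal X^{\rm res}$ is the subcategory generated, under colimits and the group action, by the $\mathcal X^{\mathfrak t}$ with $\mathfrak t$ defined over $k$. We call $\mathcal X$ *restricted* if $\mathcal X^{\rm res}=\mathcal X$.

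For a torus, $\mathcal X^{\rm res}$ is generated by the objects on which the arc group acts through a character sheaf. Any category generated by Iwahori-equivariant objects is restricted. So is the category compactly induced from any type, of any depth. In 5.1 we show that every nonzero category has a nonzero restricted part after an extension of $k$.

**Theorem 1.3.** *If $\mathcal C$ is a restricted $LG$-category, then $\Phi$ is an equivalence for every $P$, and both sides are restricted $LM$-categories.*

**Theorem 1.4.** *Let $\mathcal C$ be any $LG$-category.*

1. *$\Phi$ induces an equivalence $(\mathcal C^{LU})^{\rm res}\simeq(\mathcal C_{L\bar U})^{\rm res}$.*
2. *$\Phi$ is conservative, and its image generates $\mathcal C_{L\bar U}$ under colimits.*

**Corollary 1.5.** *Let $\mathcal C$ be any $LG$-category.*

1. Second adjunction: *for every restricted $LM$-category $\mathcal X$,*
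$$\mathrm{Fun}_{LG}\big(\mathrm{Ind}_{LP}^{LG}\mathcal X,\ \mathcal C\big)\simeq \mathrm{Fun}_{LM}\big(\mathcal X,\ \mathcal C_{L\bar U}\big).$$
2. Cuspidality: *if one of $\mathcal C^{LU}$, $\mathcal C^{L\bar U}$, $\mathcal C_{LU}$, $\mathcal C_{L\bar U}$ vanishes, then all four do.*

The hypothesis of 1.3 cannot be dropped. Since I have not seen Yang's example, the appendix gives one; I claim no priority for the failure.

The strategy comes from Dat [Da, §§3, 5, 9]. He computes a Jacquet module on the image of a "good" idempotent by moving a point along a line in the building and checking that each wall can be crossed. Second adjointness then follows if there are enough good idempotents. Two new difficulties arise for categories. Crossing a wall must be an equivalence, which requires fixing the tame character. Also, equivalences on generators do not glue formally, and a closed orbit argument is needed.

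Our groups are those of Yu. For principal series they were geometrized in [KS]. The existence theorem 5.1 is modelled on those of Kim [Ki] and Fintzen [Fi], and refines Yang's categorical Moy–Prasad theory [Ya1]. Closely related structure theorems of Dhillon, Varshavsky and Yang are announced in [Ya2]. We give an independent proof of what we need.

**1.6 Organization of the article.** Section 2 treats a single wall, in finite dimension. Section 3 defines types and computes their Jacquet modules. Section 4 deduces 1.4(1). Section 5 shows that types exist, which gives 1.4(2). Section 6 proves 1.3.

**1.7 Notation.** Categories are cocomplete DG categories, and functors are continuous unless stated otherwise. An *$H$-category* is a module over the convolution category $D(H)$ of D-modules. We put $\mathrm{Ind}_Q^H=D(H)\otimes_{D(Q)}-$. Extensions $k'$ of $k$ are algebraically closed. All constructions below commute with $\mathcal X\mapsto\mathcal X_{k'}$.

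We use the following standard facts ([Be], [FG, §20], [Ga], [Ch, App. B]).

- **(a)** Let $N$ be a pro-unipotent group scheme with an additive character $\theta$. Then $\mathcal X^{N,\theta}$ is a full subcategory of $\mathcal X$, with a continuous right adjoint $\mathrm{Av}^{N,\theta}$ that commutes with equivariant functors. If $N=N_1N_2$, then $\mathrm{Av}^N=\mathrm{Av}^{N_1}\mathrm{Av}^{N_2}$. If subgroups $N_i$ shrink to $1$, then $\mathcal X$ is the colimit of the $\mathcal X^{N_i}$ under inclusion, and their limit under averaging.
- **(b)** If $LU$ is the increasing union of group schemes $U_i$, then $\mathcal C^{LU}=\bigcap\mathcal C^{U_i}$, and $\mathcal C_{LU}=\operatorname{colim}\mathcal C^{U_i}$ under averaging.
- **(c)** Let $S$ be a torus and $\lambda\in\mathrm{Lie}(S)^*$. The *$\lambda$-monodromic part* $\mathcal X^\lambda$ is the full subcategory generated by $(S,\lambda)$-equivariant objects. Its right adjoint is convolution with an object of $D(S)$. An $S$-equivariant functor which is an equivalence on $(S,\lambda)$-equivariant objects is an equivalence on $\lambda$-monodromic parts.
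- **(d)** If a torus or a vector group $A$ acts on $\mathcal X\ne0$, then $\mathcal X_{k'}^{A,\lambda}\neq0$ for some $k'$ and some $\lambda\in\mathrm{Lie}(A)^*\otimes k'$. Indeed, these categories are the geometric fibres of the weak invariants, which form a nonzero module over $\mathrm{QCoh}(\mathrm{Lie}(A)^*)$.

## 2 Heisenberg groups and wall crossing

**2.1 The Weil category.** Let $H$ be a connected reductive group and $W$ a symplectic representation of $H$. Put $\mathcal G=H\ltimes\mathrm{Heis}(W)$. A $\mathcal G$-category is *genuine* if the central $\mathbb G_a$ acts through the exponential character.

The group $\mathcal G$ acts on the Weyl algebra $A$ of $W$. The derivative of this action is inner, through the usual map from $\mathrm{Lie}\,\mathcal G$ to elements of degree at most $2$. Hence $\Omega=A\text{-mod}$ is a genuine $\mathcal G$-category [FG, §20].

Choose a Lagrangian splitting, so that $\Omega=D(\Lambda)$. The action functor from the genuine part of $D(\mathrm{Heis}(W))$ to $\mathrm{End}(\Omega)=D(\Lambda\times\Lambda)$ is a partial Fourier transform, up to a change of variables and an exponential twist. It is therefore an equivalence. Since $\mathrm{Vect}$ is a retract of $\Omega$, the category $\mathrm{End}(\Omega)$ is Morita equivalent to $\mathrm{Vect}$.

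Thus, for genuine $\mathcal X$, evaluation is a $\mathcal G$-equivariant equivalence
$$\mathcal Y\otimes\Omega\simeq\mathcal X,\qquad \mathcal Y=\mathrm{Fun}_{\mathrm{Heis}(W)}(\Omega,\mathcal X),$$
where $\mathcal G$ acts on $\mathcal Y$ through $H$. This is the categorical Stone–von Neumann theorem. In particular, if $\mathcal X\neq0$, then $\mathcal X^{W'}\ne0$ for every isotropic subspace $W'$.

**Proposition 2.2.** *Let $S\subset H$ be a maximal torus and $\gamma$ a regular cocharacter of $S$. Let $N_\pm\subset H$ and $W_\pm\subset W$ be the parts of positive and negative $\gamma$-weight. Suppose that $S$ acts trivially on the weight zero part $W_0$. Let $\mathcal X$ be a genuine $\mathcal G$-category.*

1. *If $\mathcal X\neq0$, then $\mathcal X^{N_+W_+}\ne0$.*
2. *For every $\lambda$, the functor $\mathrm{Av}^{N_-W_-}:(\mathcal X^{N_+W_+})^\lambda\to(\mathcal X^{N_-W_-})^\lambda$ is an equivalence.*

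*Proof.* For $W=0$ both statements are known. The first is the highest weight theorem of [BGO]. In the second, the functor on $(S,\lambda)$-equivariant objects is convolution with the $*$-extension of a rank one local system on the big cell. This kernel is invertible ([BB]; see also [GRV, §5]), and 1.7(c) applies.

In general, write $\mathcal X=\mathcal Y\otimes\Omega$ and put $\Omega_\pm=\Omega^{W_\pm}$. We have $\Omega=D(W_-)\otimes\Omega(W_0)$, where $\Omega(W_0)$ is the Weil category of $W_0$. In the first factor, the $W_+$-invariant objects are those supported at $0$, and the $W_-$-invariant objects are the constant ones. So $\mathrm{Av}^{W_-}:\Omega_+\to\Omega_-$ is an $S$-equivariant equivalence. Moreover, $S$ acts on both categories through one character sheaf $\nu$, since it acts trivially on $\Omega(W_0)$.

The category $\Omega_+$ is generated by $A/AW_+$, whose $\gamma$-weights are bounded above. So $\mathrm{Lie}\,N_+$ acts locally nilpotently on this module, and $\Omega_+\subset\Omega^{N_+}$. Likewise $\Omega_-\subset\Omega^{N_-}$. It follows that
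$$(\mathcal X^{N_\pm W_\pm})^\lambda=(\mathcal Y^{N_\pm})^{\lambda-\nu}\otimes\Omega_\pm ,$$
and similarly without the monodromy condition. The functor in (2) is $\mathrm{Av}^{N_-}\otimes\mathrm{Av}^{W_-}$. Both assertions now follow from the case $W=0$, applied to $\mathcal Y$. ∎

**2.3 Adjointable functors.** Consider a $Q$-equivariant functor $E(\mathcal X)\to E'(\mathcal X)$ that depends naturally on a category $\mathcal X$ with a group action. We call it *adjointable* if it has a continuous $Q$-equivariant right adjoint which commutes with all equivariant functors $\mathcal X\to\mathcal X'$. This property is preserved by composition and by induction to a larger group.

**Lemma 2.4.** *The following functors are adjointable.*

1. *The inclusion $\mathcal X^{N,\theta}\subset\mathcal X$, if $Q$ normalizes $(N,\theta)$.*
2. *The action functor $\mathrm{Ind}_{Q'}^Q\mathcal X\to\mathcal X$, if $Q/Q'$ is ind-proper.*
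3. *The action functor $\mathrm{Ind}_{Q'}^Q\mathcal X^{N',\theta}\to\mathcal X^{N,\theta}$, in the following situation. The groups $N\subset N'$ are pro-unipotent, normal and of finite codimension in a group scheme $Q$, with $N'/N$ a vector group. The character $\theta$ of $N'$ has $Q$-invariant restriction to $N$. Its $Q$-orbit is closed in the affine space $\mathbb A$ of extensions of $\theta|_N$ to $N'$. The group $Q'$ is the identity component of its stabilizer.*

*Proof.* In (1) the adjoint is averaging. In (2), for $\mathcal X=D(Q)$, the functor is the ind-proper direct image along $Q\times^{Q'}Q\to Q$. Its right adjoint is $!$-pullback, which is a bimodule functor. Tensoring with $\mathcal X$ gives the claim.

In (3), $N'/\ker(\theta|_N)$ is a vector group. Fourier transform makes $\mathcal X^{N,\theta}$ a $Q$-equivariant module over $(D(\mathbb A),\otimes^!)$, whose fibre at $\theta$ is $\mathcal X^{N',\theta}$. Let $i:O\to\mathbb A$ be the closed orbit. The adjoint pair $(i_*,i^!)$ shows that
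$$\mathcal X^{N,\theta}\otimes_{D(\mathbb A)}D(O)\to\mathcal X^{N,\theta}$$
is adjointable. An equivariant $D(O)$-module is induced from its fibre over the stabilizer [Ga], [Be]. Finally, (2) lets us pass from the stabilizer to its identity component. ∎

## 3 Types and commutation with the Jacquet functors

Fix a maximal torus $T\subset M$. The definitions 3.1–3.4 are stated for $G$ and apply equally to $M$.

**3.1 Gradings.** Put $\mathfrak L=\mathfrak g((t))$ and $V=X_*(T)\otimes\mathbb R$. Fix a nondegenerate invariant form $\kappa$ on $\mathfrak g$, and put $(Y,Z)=\mathrm{Res}\,\kappa(Y,Z)\,dt/t$.

A point $x\in V$ grades $\mathfrak L$: the space $t^m\mathfrak g_\alpha$ has degree $\alpha(x)+m$, where $\alpha$ is a root or $0$. For a graded subspace $\mathfrak a$ we write $\mathfrak a_r$, $\mathfrak a_{>r}$ and $\mathfrak a_{\ge r}$. The form pairs degree $r$ with degree $-r$. Let $G_x\subset LG$ be the connected reductive group with Lie algebra $\mathfrak L_0$.

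Over the field of Hahn series, a homogeneous element $Z$ of degree $r$ equals $t^r\mathrm{Ad}(t^{-x})Z(1)$. In particular, the degree of a nonzero homogeneous semisimple element is the valuation of its nonzero eigenvalues, so it does not depend on $x$.

This formula also lets us apply Vinberg's theory [Vi1], [Vi2]. Let $\mathfrak a$ be the centralizer of a commuting family of homogeneous semisimple elements, and let $R$ be the connected group with Lie algebra $\mathfrak a_0$. Then:

- **(V1)** The Jordan components of an element of $\mathfrak a_r$ lie in $\mathfrak a_r$. Semisimple elements have closed $R$-orbits.
- **(V2)** A nilpotent element of $\mathfrak a_r$ has weight $2$ for some cocharacter of $R$.
- **(V3)** The maximal commutative subspaces of $\mathfrak a_r$ consisting of semisimple elements (Cartan subspaces) are $R$-conjugate.

**3.2 Polar data.** A *polar datum* is a pair $(x,\Gamma)$ with $\Gamma=\Gamma_1+\dots+\Gamma_d$. Here the $\Gamma_i\in\mathfrak L_{-s_i}$ are nonzero, semisimple and commute, and the *depths* satisfy $0=s_0<s_1<\dots<s_d$. We allow $d=0$.

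Let $\mathfrak L^0=\mathfrak h$ be the common centralizer of the $\Gamma_i$. For $i\ge1$, let $\mathfrak L^i$ be the image of $\mathrm{ad}\,\Gamma_i$ on the centralizer of $\Gamma_{i+1},\dots,\Gamma_d$. Then $\mathfrak L=\bigoplus\mathfrak L^i$ is an orthogonal graded decomposition, and $\mathrm{ad}\,\Gamma_i$ is bijective on $\mathfrak L^i$ for $i\geq1$. We have
$$[\mathfrak L^l,\mathfrak L^i]\subset\mathfrak L^i\ \ (l<i),\qquad[\mathfrak L^i,\mathfrak L^i]\subset\textstyle\bigoplus_{l\le i}\mathfrak L^l .$$

For $\rho\ge0$ put $b_i=\max(0,\min(s_i-\rho,s_i/2))$, and define
$$\mathfrak j=\bigoplus_{i\ge0}\mathfrak L^i_{>s_i/2},\qquad \mathfrak q(\rho)=\bigoplus_{i\ge0}\mathfrak L^i_{\ge b_i},\qquad W=\bigoplus_{i\ge1}\mathfrak L^i_{s_i/2},\qquad\theta=(\Gamma,\cdot).$$
Since $s_i$ and $b_i$ are nondecreasing in $i$, both $\mathfrak j$ and $\mathfrak q(\rho)$ are subalgebras. Let $J$, $J_{>\rho}$, $J_{\geq\rho}$, $Q(\rho)$ and $H$ be the connected groups with Lie algebras $\mathfrak j$, $\mathfrak j_{>\rho}$, $\mathfrak j_{\geq\rho}$, $\mathfrak q(\rho)$ and $\mathfrak h_0$.

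**Lemma 3.3.**

1. *$[\mathfrak q(\rho),\mathfrak j_{>\rho}]\subset\mathfrak j_{>\rho}\cap\ker\theta$. In particular, $\theta$ is a character of $J$.*
2. *The form $\theta([\cdot,\cdot])$ is symplectic on $W$. For any $LG$-category $\mathcal X$, the group $Q(0)$ makes $\mathcal X^{J,\theta}$ a genuine $H\ltimes\mathrm{Heis}(W)$-category.*
3. *Let $\rho>0$. Put $\mathfrak z=\bigoplus_{s_i\le\rho}\mathfrak L^i$ and $\mathfrak b=\bigoplus_{\rho<s_i<2\rho}\mathfrak L^i_{-\rho}$. Then $Q(\rho)$ normalizes $J_{\ge\rho}$. The extensions of $\theta|_{J_{>\rho}}$ to $J_{\ge\rho}$ form the affine space $\theta+(\mathfrak z_{-\rho}\oplus\mathfrak b)$. The unipotent radical of $Q(\rho)$ acts on it through the full group of translations by $\mathfrak b$. The orbit of $\theta$ is closed, and its stabilizer has identity component $Q(\rho-\varepsilon)$ for small $\varepsilon>0$.*

*Proof.* Let $Z\in\mathfrak L^l_{\ge b_l}$, and let $Y\in\mathfrak L^i$ have degree $a$, with $a>s_i/2$ and $a\ge\rho$. The bracket $[Z,Y]$ has degree at least $a$. If $l\le i$, it clearly lies in $\mathfrak j$. If $l>i$, it lies in $\mathfrak L^l$ and has degree at least $a+b_l$. This exceeds $s_l/2$, because either $\rho>s_l/2$ or $b_l=s_l/2$. So $\mathfrak q(\rho)$ normalizes $\mathfrak j_{>\rho}$ and $\mathfrak j_{\ge\rho}$.

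Next, $\theta([Z,Y])=([\Gamma,Z],Y)$. The element $[\Gamma,Z]$ lies in $\mathfrak L^l$ and has degree at least $b_l-s_l\ge-\max(\rho,s_l/2)$. It is therefore orthogonal to $\mathfrak j_{>\rho}$. This proves (1).

For (2), note that $\mathfrak q(0)=\mathfrak h_0\oplus W\oplus\mathfrak j$ and $[W,W]\subset\mathfrak j$. The form is nondegenerate because $\mathrm{ad}\,\Gamma_i$ maps $\mathfrak L^i_{s_i/2}$ bijectively onto $\mathfrak L^i_{-s_i/2}$.

For (3), the dual of $\mathfrak j_{\ge\rho}/\mathfrak j_{>\rho}$ is $\mathfrak z_{-\rho}\oplus\mathfrak b$. The unipotent radical acts trivially on this quotient, so it acts on the affine space by translations.

The derivative of the orbit map of $\theta$ sends $Z\in\mathfrak q(\rho)$ to $\sum_{\rho\le s_i<2\rho}[Z^i,\Gamma_i]$, where $Z^i$ is the component of $Z$ in $\mathfrak L^i_{s_i-\rho}$. Its kernel is $\mathfrak q(\rho-\varepsilon)$, and it maps $\mathfrak q(\rho)_{>0}$ onto $\mathfrak b$.

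The reductive part $R$ of $Q(\rho)$ has Lie algebra $\mathfrak z_0$ and fixes the components of $\Gamma$ of depth greater than $\rho$. Let $\Gamma'$ be the component of depth $\rho$, possibly zero. The orbit is then a translate of $R\Gamma'+\mathfrak b$, which is closed by (V1). ∎

**Definition 3.4.** A *type* is a triple $\mathfrak t=(x,\Gamma,\lambda)$ such that:

- $(x,\Gamma)$ is a polar datum;
- $H$ is a subtorus $S$ of $T$, and $S$ acts trivially on $W$;
- $\lambda\in\mathrm{Lie}(S)^*$.

We put $\mathcal X^{\mathfrak t}=(\mathcal X^{J,\theta})^\lambda$.

For example, if $\Gamma=0$ and $x$ lies in an alcove, then $SJ$ is an Iwahori subgroup.

Fix a central cocharacter $\gamma$ of $M$ whose weights on $\mathrm{Lie}\,U$ are positive.

**Theorem 3.5.** *Let $\mathfrak t=(x,\Gamma,\lambda)$ be a type of $M$. For $\tau$ outside a discrete subset of $\mathbb R$, the triple $\mathfrak t_\tau=(x+\tau\gamma,\Gamma,\lambda)$ is a type of $G$. For every $LG$-category $\mathcal C$, the functors*
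$$(\mathcal C^{LU})^{\mathfrak t}\xrightarrow{\ \mathrm{Av}\ }\mathcal C^{\mathfrak t_\tau}\xrightarrow{\ \mathrm{pr}\ }(\mathcal C_{L\bar U})^{\mathfrak t}$$
*are equivalences, and their composite is $\Phi$.*

*Proof.* The pair $(x+\tau\gamma,\Gamma)$ is a polar datum for $G$. We index the associated objects by $\tau$. They are graded by $\gamma$, and their weight zero parts are the objects attached to $\mathfrak t$ in $M$. Call $\tau$ a *wall* if $\gamma$ acts nontrivially on $\mathrm{Lie}(H_\tau)\oplus W_\tau$. Walls form a discrete set, and $\mathfrak t_\tau$ is a type when $\tau$ is not a wall.

We have a decomposition $J_\tau=\bar U_\tau J_MU_\tau$, valid in any order, and $\theta$ is trivial on $U_\tau$ and $\bar U_\tau$. As $\tau\to+\infty$, the groups $U_\tau$ exhaust $LU$ and the groups $\bar U_\tau$ shrink to $1$. The reverse holds as $\tau\to-\infty$.

Put $\mathcal C_\tau=\mathcal C^{\mathfrak t}\cap\mathcal C^{U_\tau}\cap\mathcal C^{\bar U_\tau}$, which equals $\mathcal C^{\mathfrak t_\tau}$ off the walls. For $\sigma>\tau$, fact 1.7(a) shows that $\mathrm{Av}^{\bar U_\tau}$ maps $\mathcal C_\sigma$ to $\mathcal C_\tau$. From now on, indices of this system avoid the walls.

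*Step 1: the transition functors are equivalences.* It suffices to cross one wall $w$. The centralizer of $\gamma$ in $H_w$ is $S$, and $S$ acts trivially on the weight zero part of $W_w$. So 2.2 applies to $\mathcal X=\mathcal C^{J_w,\theta}$. For small $\varepsilon>0$, the group $J_{w\pm\varepsilon}$ is generated by $J_w$, $N_\pm$ and $\exp W_\pm$. Hence $\mathcal C_{w\pm\varepsilon}=(\mathcal X^{N_\pm W_\pm})^\lambda$, and the transition functor is the equivalence of 2.2(2).

*Step 2: $(\mathcal C^{LU})^{\mathfrak t}=\lim_{\tau\to+\infty}\mathcal C_\tau$.* By 1.7(a), the functor $a\mapsto(\mathrm{Av}^{\bar U_\tau}a)_\tau$ identifies $\mathcal C$ with $\lim\mathcal C^{\bar U_\tau}$. Its inverse is $(a_\tau)\mapsto\operatorname{colim}a_\tau$. If $a\in(\mathcal C^{LU})^{\mathfrak t}$, then each average lies in $\mathcal C_\tau$. Conversely, suppose $a_\tau\in\mathcal C_\tau$ for all $\tau$. Then $\operatorname{colim}_{\sigma\ge\tau}a_\sigma$ lies in $\mathcal C^{\mathfrak t}\cap\mathcal C^{U_\tau}$ for every $\tau$.

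*Step 3: $(\mathcal C_{L\bar U})^{\mathfrak t}=\operatorname{colim}_{\tau\to-\infty}\mathcal C_\tau$.* The projector attached to $\mathfrak t$ commutes with each $\mathrm{Av}^{\bar U_\tau}$. So the left side is $\operatorname{colim}_\tau(\mathcal C^{\mathfrak t}\cap\mathcal C^{\bar U_\tau})$.

For $\sigma\le\tau$, the set $\bar U_\tau J_MU_\sigma=J_\tau\cap J_\sigma$ is a group. By 1.7(a), $\mathcal C^{\mathfrak t}\cap\mathcal C^{\bar U_\tau}$ is therefore the colimit over $\sigma\le\tau$ of its subcategories of $U_\sigma$-invariant objects. In the resulting colimit over pairs $\sigma\le\tau$, the diagonal is cofinal.

Steps 1–3 show that both functors are equivalences. Their composite is $\Phi$ because $\mathrm{pr}\circ\mathrm{Av}^{\bar U_\tau}=\mathrm{pr}$. ∎

## 4 Second adjointness

**Proposition 4.1.** *Let $\mathfrak t$ be a type of $M$. For $LM$-categories $\mathcal X$, the action functor*
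$$u_{\mathfrak t}:\ \mathrm{Ind}_{Q(0)}^{LM}\mathcal X^{\mathfrak t}\to\mathcal X$$
*is adjointable.*

*Proof.* For large $\rho$, the group $Q(\rho)$ is a parahoric subgroup and $J_{>\rho}$ is a normal subgroup on which $\theta$ is trivial. Since $LM/Q(\rho)$ is ind-proper, parts (1) and (2) of 2.4 show that $\mathrm{Ind}_{Q(\rho)}^{LM}\mathcal X^{J_{>\rho},\theta}\to\mathcal X$ is adjointable.

Now let $\rho$ decrease to $0$. The groups jump finitely many times. At each jump, 3.3(3) and 2.4(3) show that
$$\mathrm{Ind}_{Q(\rho-\varepsilon)}^{Q(\rho)}\mathcal X^{J_{\ge\rho},\theta}\to\mathcal X^{J_{>\rho},\theta}$$
is adjointable.

Finally, $Q(0)$ acts on $\mathcal X^{J,\theta}$ through $S\times\mathrm{Heis}(W)$, so its action commutes with the $\lambda$-monodromic projector. Thus $\mathcal X^{\mathfrak t}\subset\mathcal X^{J,\theta}$ is adjointable. Inducing these functors to $LM$ and composing them gives $u_{\mathfrak t}$. ∎

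**4.2 Proof of 1.4(1).** Put $\mathcal A=\mathcal C^{LU}$ and $\mathcal B=\mathcal C_{L\bar U}$. By 3.5, $\Phi$ induces an equivalence $\Phi'$ between the sources of $u_{\mathfrak t}$ for $\mathcal A$ and for $\mathcal B$. Let $r$ denote the right adjoints given by 4.1. For $\xi$ in the source of $u_{\mathfrak t}$ and any $a'\in\mathcal A$,
$$\mathrm{Hom}(u_{\mathfrak t}\xi,a')=\mathrm{Hom}(\xi,ra')=\mathrm{Hom}(\Phi'\xi,r\Phi a')=\mathrm{Hom}(\Phi u_{\mathfrak t}\xi,\Phi a').$$
The objects $u_{\mathfrak t}\xi$ generate $\mathcal A^{\rm res}$ under colimits. Hence
$$\mathrm{Hom}(a,a')\xrightarrow{\sim}\mathrm{Hom}(\Phi a,\Phi a')\qquad(a\in\mathcal A^{\rm res},\ a'\in\mathcal A).\tag{$*$}$$
So $\Phi$ is fully faithful on $\mathcal A^{\rm res}$. Its image lies in $\mathcal B^{\rm res}$, is closed under colimits, and contains the generators of $\mathcal B^{\rm res}$. ∎

**4.3 Proof of 1.5(1).** The left side equals $\mathrm{Fun}_{LM}(\mathcal X,\mathcal C^{LU})$. An equivariant functor out of a restricted category lands in the restricted part of its target. Now apply 1.4(1). ∎

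## 5 Existence of types

**Theorem 5.1.** *If $\mathcal X$ is a nonzero $LM$-category, then $\mathcal X_{k'}^{\mathfrak t}\ne0$ for some extension $k'$ and some type $\mathfrak t$ of $M$ over $k'$.*

We work in $\mathfrak L=\mathfrak m((t))$ and omit extensions of scalars from the notation. Say that $(x,\rho)\in V\times\mathbb R_{\ge0}$ *occurs* if, over some extension of $k$, there is a polar datum $(x,\Gamma)$ with $s_i>\rho$ for all $i\geq1$ and $\mathcal X^{J_{>\rho},\theta}\ne0$. By 1.7(a), $(x,\rho)$ occurs for large $\rho$, with $\Gamma=0$.

**Lemma 5.2.** *The function $\rho$ attains its minimum on the set of pairs that occur.*

*Proof.* Let $a,b$ range over the affine functions $\alpha+m$ on $V$, where $\alpha$ is a root or $0$ and $m\in\mathbb Z$. The equations $a=b$, $2a+b=0$ and $a=\rho$ define a locally finite hyperplane arrangement in $V\times\mathbb R_{\ge0}$.

Suppose that $(x,\rho)$ occurs with datum $\Gamma$, and let $(x',\rho')$ lie in the closure of its facet. Every $x$-homogeneous element is $x'$-homogeneous. By 3.1, the $\Gamma_i$ keep their depths, and $s_i\ge\rho'$ for $i\geq1$. Delete from $\Gamma$ the component of depth $\rho'$, if there is one.

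The lattice attached to $(x',\rho')$ and this new datum is topologically spanned by the $x$-homogeneous $Y\in\mathfrak L^i$ whose $x'$-degree exceeds $\max(\rho',s_i/2)$. A strict inequality that holds at a point of the closure holds on the whole facet. So this lattice is contained in $\mathfrak j_{>\rho}$. The deleted component is orthogonal to it, so the two characters agree there. Hence $(x',\rho')$ occurs.

The set of pairs that occur is therefore closed. It is stable under translation by $X_*(T)$, and $V/X_*(T)$ is compact. ∎

**Lemma 5.3.** *This minimum is $0$.*

*Proof.* Suppose that $(x,\rho)$ occurs with datum $\Gamma$ and that $\rho>0$. Apply 1.7(d) to $J_{\ge\rho}/J_{>\rho}$. We obtain an extension $\theta+v$ of the character with $\mathcal X^{J_{\ge\rho},\theta+v}\ne0$. By 3.3(3), we may conjugate so that $v\in\mathfrak h_{-\rho}$.

Let $v=v_s+v_n$ be the Jordan decomposition. By (V1) and (V2), there is a cocharacter $\mu$ of $M_x$ which fixes $v_s$ and all $\Gamma_i$, and for which $v_n$ has weight $2$. After conjugating by $M_x$, we may assume $\mu\in X_*(T)$.

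Put $W'=\bigoplus_{s_i\ge2\rho}\mathfrak L^i_{s_i/2}$. We have $[W',W']\subset\mathfrak j_{>\rho}$. By 3.3 and for degree reasons, $[W',\mathfrak j_{\ge\rho}]$ lies in $\mathfrak j_{\ge\rho}$ and is killed by $\theta+v$. So $\mathcal X^{J_{\ge\rho},\theta+v}$ is a genuine $\mathrm{Heis}(W')$-category.

The part $W'_+$ of positive $\mu$-weight is isotropic. By 2.1, $\mathcal X$ has nonzero objects equivariant for $\exp(\mathfrak j_{\ge\rho}\oplus W'_+)$ with the character $(\Gamma+v,\cdot)$.

For small $\varepsilon>0$, put $x'=x+\varepsilon\mu$ and $\rho'=\rho-\varepsilon$. Then $(x',\Gamma+v_s)$ is a polar datum whose nonzero depths exceed $\rho'$. Its lattice $\mathfrak j'_{>\rho'}$ is cut out by the following conditions:

- $x'$-degree greater than $\rho'$, on $\mathfrak h$ and on the $\mathfrak L^i$ with $s_i<2\rho$;
- $x'$-degree greater than $s_i/2$, on the remaining $\mathfrak L^i$.

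Hence $\mathfrak j'_{>\rho'}\subset\mathfrak j_{\ge\rho}\oplus W'_+$. The element $v_n$ has $x'$-degree $-\rho+2\varepsilon$, so it is orthogonal to $\mathfrak j'_{>\rho'}$. Thus $(x',\rho')$ occurs, and $\rho$ was not minimal. ∎

**5.4 Proof of 5.1.** By the two lemmas, $\mathcal X^{J,\theta}\ne0$ for some polar datum $(x,\Gamma)$. After conjugating by $M_x$, we may assume that $H$ has a maximal torus $S\subset T$. Choose $\mu\in X_*(S)$ that is orthogonal to no nonzero weight of $S$ in $\mathfrak h_0\oplus W$.

Put $x'=x+\varepsilon\mu$ with $\varepsilon>0$ small. For the datum $(x',\Gamma)$ we have $H'=S$ and $W'=W^S$. The group $J'$ is generated by $J$, $N_+$ and $\exp W_+$. So $\mathcal X^{J',\theta}\ne0$ by 2.2(1). Finally, 1.7(d) applied to $S$ provides $\lambda$. ∎

**5.5 Proof of 1.4(2) and 1.5(2).** The kernel of $\Phi$ is an $LM$-category. So is the quotient of $\mathcal B$ by the subcategory generated by the image of $\Phi$.

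Let $\mathfrak t$ be a type over $k'$. By 3.5 applied to $\mathcal C_{k'}$, the $\mathfrak t$-part of the kernel is zero. The $\mathfrak t$-part of the quotient is generated by the image of $\mathcal B_{k'}^{\mathfrak t}=\Phi(\mathcal A_{k'}^{\mathfrak t})$, so it is zero too. By 5.1, both categories vanish. This proves 1.4(2).

For 1.5(2), apply 3.5 to $P$ and to $\bar P$. The $\mathfrak t$-part of each of the four categories is equivalent to $\mathcal C_{k'}^{\mathfrak t_\tau}$, and 5.1 concludes. ∎

## 6 Restricted categories

Fix a faithful representation of $G$; eigenvalues refer to it. For a type of $G$, put $\tilde J=SJ$ and $\tilde{\mathfrak j}=\mathrm{Lie}\,\tilde J$. The form is nondegenerate on $\mathrm{Lie}\,S=\mathfrak h_0$, so we may view $\lambda$ as an element of $\mathrm{Lie}\,S$. Then $\Gamma+\lambda$ defines a character of $\tilde{\mathfrak j}$, and hence a character sheaf on $\tilde J$.

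**Lemma 6.1.** *Every $Z\in\Gamma+\lambda+\tilde{\mathfrak j}^\perp$ has the same eigenvalues as $\Gamma+\lambda$, modulo elements of positive valuation.*

*Proof.* We have $\tilde{\mathfrak j}^\perp=\mathfrak h_{>0}\oplus\bigoplus_{i\ge1}\mathfrak L^i_{\ge-s_i/2}$. The coset is stable under $Q(0)$, by 3.3(1) and because $S$ centralizes $W$. For $i\geq1$, say that an element of $\mathfrak L^i_a$ has *height* $a+s_i/2$.

Let $Y\in\mathfrak L^i_{c+s_i/2}$, with $i\ge1$ and $c\ge0$. Then $[Y,\Gamma_i]$ has height $c$, and every element of $\mathfrak L^i$ of height $c$ has this form. By the bracket relations of 3.2, all components outside $\mathfrak h$ of
$$[Y,\Gamma-\Gamma_i],\qquad [Y,\lambda],\qquad [Y,\tilde{\mathfrak j}^\perp]$$
have height greater than $c$. Successive conjugations by elements $\exp Y$ therefore remove the components of $Z$ outside $\mathfrak h$, in order of increasing height. The process converges, so we may assume $Z=\Gamma+\lambda+Z'$ with $Z'\in\mathfrak h_{>0}$.

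Now conjugate by $t^x$. Then $\Gamma$ becomes $\sum t^{-s_i}\Gamma_i(1)$, and $Z'$ acquires positive valuation. On each joint eigenspace of the $\Gamma_i(1)$, the operator $Z$ is the sum of a scalar, $\lambda$, and an operator of positive valuation. The claim follows. ∎

**Lemma 6.2.** *Let $\mathcal C$ be restricted, and let $\mathfrak t'=(x',\Gamma',\lambda')$ be a type of $G$ over $k'$ with $\mathcal C_{k'}^{\mathfrak t'}\ne0$. Then $\lambda'$ and all the $\Gamma'_i(1)$ have their eigenvalues in $k$.*

*Proof.* The category $\mathcal C$ is generated by convolutions $f*c$, where $f\in D(LG)$ and $c$ is $\tilde J$-equivariant for the character sheaf of a type $(x,\Gamma,\lambda)$ over $k$. Averaging over $\tilde J'$ is nonzero on one of these. So there is a nonzero D-module on $LG_{k'}$ that is twisted equivariant for $\tilde J'$ on the left and for $\tilde J$ on the right.

This D-module has a nonzero fibre at some geometric point $g$. The two character sheaves must then agree on the identity component $\Delta$ of $\tilde J'\cap g\tilde Jg^{-1}$. Equivalently, the two characters of $\mathrm{Lie}\,\Delta$ differ by the differential of a homomorphism $\Delta\to\mathbb G_m$.

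Such a homomorphism factors through a subtorus of $S$, so it extends to some $\nu\in X^*(S)$. Thus $\Gamma'+\lambda'$ and $\mathrm{Ad}(g)(\Gamma+\lambda+\nu)$ agree on $\tilde{\mathfrak j}'\cap\mathrm{Ad}(g)\tilde{\mathfrak j}$. This means that
$$(\Gamma'+\lambda'+\tilde{\mathfrak j}'^\perp)\cap\mathrm{Ad}(g)(\Gamma+\lambda+\nu+\tilde{\mathfrak j}^\perp)\ne\emptyset .$$

The eigenvalues of $\Gamma'+\lambda'$ are the sums $c_0+\sum c_it^{-s'_i}$, where $(c_0,c_1,\dots)$ runs over the joint eigenvalues of $(\lambda',\Gamma'_1(1),\dots)$. By 6.1 they coincide with the eigenvalues of $\Gamma+\lambda+\nu$, whose coefficients lie in $k$. ∎

**6.3 Proof of 1.3.** We first show that $\mathcal B=\mathcal C_{L\bar U}$ is restricted. Suppose that $\mathcal Q=\mathcal B/\mathcal B^{\rm res}$ is nonzero. By 5.1, $\mathcal Q_{k'}^{\mathfrak t}\ne0$ for some type $\mathfrak t=(x,\Gamma,\lambda)$ of $M$ over an extension $k'$. Then $\mathcal B_{k'}^{\mathfrak t}\ne0$, and so $\mathcal C_{k'}^{\mathfrak t_\tau}\ne0$ by 3.5. By 6.2, $\lambda$ and the $\Gamma_i(1)$ have eigenvalues in $k$.

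The torus $S$ is a subtorus of $T$, so it is defined over $k$. Hence $\lambda$ is defined over $k$ as well.

We now make the $\Gamma_i$ rational, one at a time. Suppose that $\Gamma_l$ is defined over $k$ for all $l>i$. The centralizer $\mathfrak a$ of $S$ and of these $\Gamma_l$ in $\mathfrak m((t))$ is then defined over $k$. By (V3), an element of its degree zero group conjugates $\Gamma_i$ into $\mathfrak c\otimes k'$, where $\mathfrak c\subset\mathfrak a_{-s_i}$ is a Cartan subspace over $k$. The weights of $\mathfrak c$ in the faithful representation span $\mathfrak c^*$, and they take values in $k$ on this conjugate. So the conjugate lies in $\mathfrak c$.

Thus $\mathfrak t$ is conjugate under $LM(k')$ to a type $\mathfrak t_0$ defined over $k$, and $\mathcal Q^{\mathfrak t_0}\ne0$. But $\mathcal Q^{\mathfrak t_0}$ is generated by the image of $\mathcal B^{\mathfrak t_0}\subset\mathcal B^{\rm res}$, which is zero. This contradiction shows that $\mathcal B=\mathcal B^{\rm res}$.

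Now let $a'\in\mathcal A=\mathcal C^{LU}$ be right orthogonal to $\mathcal A^{\rm res}$. By $(*)$, the object $\Phi a'$ is right orthogonal to $\Phi(\mathcal A^{\rm res})=\mathcal B$. So $\Phi a'=0$, and $a'=0$ by 1.4(2). Hence $\mathcal A=\mathcal A^{\rm res}$, and $\Phi$ is an equivalence by 1.4(1). ∎

## A An example

Let $G=SL_2$, with root subgroups $u(x)$ (upper triangular) and $\bar u(y)$ (lower triangular). Let $K_1$ be the first congruence subgroup. Let $z:K_1\to\mathbb G_a$ be the coefficient of $t$ in the lower right entry. Put $Y=LG/\ker z$ and $\mathcal C=D(Y)$.

**Proposition A.1.** *For this category, $\Phi$ is not faithful.*

*Proof.* Let $F$ be the cone of the map from the constant sheaf on $\mathbb G_a$ to $\delta_0$. Then $F$ has no cohomology, while $\mathrm{Hom}(F,\omega_{\mathbb G_a})\ne0$.

The subspace $LU\cdot K_1/\ker z$ is closed in $Y$. It is isomorphic to $k((t))/tk[[t]]\times\mathbb G_a$, with coordinates $(x,z)$. Let $a\in\mathcal C^{LU}$ be the direct image of $\omega\boxtimes F$. Then $\mathrm{Hom}(a,\omega_Y)=\mathrm{Hom}(F,\omega_{\mathbb G_a})\ne0$.

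For $m\geq0$, consider the stratum where $x$ has valuation $-m$. For $y\in t^{m+1}k[[t]]$ we have
$$\bar u(y)u(x)=u\!\left(\tfrac{x}{1+xy}\right)\mathrm{diag}\!\left(\tfrac1{1+xy},\,1+xy\right)\bar u\!\left(\tfrac y{1+xy}\right).$$
So $\bar u(y)$ preserves the stratum and translates $z$ by $x_{-m}y_{m+1}$. Since $F$ has no cohomology, averaging over these $\bar u(y)$ kills the $*$-extension of $\omega\boxtimes F$ from the stratum. Hence $\Phi a=\mathrm{pr}(\delta_0\boxtimes F)$.

The object $\delta_0\boxtimes F$ is supported on the closed $L\bar U$-stable subspace $Z=L\bar U\cdot K_1/\ker z$. Direct image and $!$-restriction for $Z\subset Y$ remain adjoint on coinvariants. Direct image along $z$ identifies $D(Z)_{L\bar U}$ with $D(\mathbb G_a)$. It sends $\omega_Z$ to $\operatorname{colim}_n\omega_{\mathbb G_a}[2n]=0$. Therefore $\mathrm{Hom}(\Phi a,\Phi\omega_Y)=0$. ∎
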